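\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\cL}{\mathcal L}
\newcommand{\dd}{\mathsf d}
\newcommand{\PV}{\mathrm{PV}}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[The one-phase problem for the fractional $p$-Laplacian]{The one-phase problem for the fractional $p$-Laplacian: regularity of the free boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We study minimizers of the Bernoulli functional for the fractional $p$-Laplacian, $0<s<1<p<\infty$, and we show that flat free boundaries are $C^{1,\alpha}$. We deduce that the free boundary of every minimizer has locally finite area and is $C^{1,\alpha}$ outside a set of dimension less than $n-2$. In the plane there are no singular points.
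\end{abstract}
\maketitle

\section{Introduction}

The fractional $p$-Laplacian is the basic example of an operator which is at once nonlocal, nonlinear and degenerate. For $0<s<1<p<\infty$ it is given, up to sign, by
$$\cL u(x)=\PV\int_{\R^n}\frac{|u(y)-u(x)|^{p-2}(u(y)-u(x))}{|x-y|^{n+sp}}\,dy.$$
Our subject is the associated one-phase problem. We consider nonnegative minimizers, in an open set $\Omega\subset\R^n$, $n\ge2$, of
\begin{equation}\label{J}
J(u)=\iint\frac{|u(x)-u(y)|^p}{|x-y|^{n+sp}}\,dx\,dy+|\{u>0\}\cap\Omega|,
\end{equation}
and we ask how regular the free boundary $F(u):=\p\{u>0\}\cap\Omega$ is.

For local energies the question was answered by Alt and Caffarelli \cite{AC} when $p=2$, and by Danielli and Petrosyan \cite{DP} for the $p$-Laplacian: the free boundary is smooth outside a set of zero surface measure.

For $p=2$ the functional \eqref{J} was introduced by Caffarelli, Roquejoffre and Sire \cite{CRSi}. The $C^{1,\alpha}$ regularity of flat free boundaries is due to De Silva and Roquejoffre \cite{DR} for $s=1/2$, and to De Silva, Savin and Sire \cite{DSS} for all $s$. The singular set has dimension at most $n-3$ by \cite{E}. These works rely on the Caffarelli--Silvestre extension. Ros-Oton and Weidner \cite{RW1,RW2} dispensed with the extension and treated linear operators with general kernels, and \cite{RW2} is the earlier result closest to ours. Higher regularity in the linear case is studied in \cite{BRW,L}.

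The problem with $p\ne2$ was recently taken up by Costa and Marcon \cite{CM}. To our knowledge the regularity of its free boundary has remained open for every $p\neq2$. We prove it in the whole range of $s$ and $p$ (see Section 2 for the definition of minimizer).

\begin{thm}\label{mainT} There are constants $\bar\eps,\alpha,A>0$, depending only on $n,s,p$, with the following property. If $u$ is a minimizer in $B_1$ and
\begin{equation}\label{flat}
B_1\cap\{x_n\le-\bar\eps\}\subset B_1\cap\{u=0\}\subset\{x_n\le\bar\eps\},
\end{equation}
then $F(u)\cap B_{1/2}$ is a $C^{1,\alpha}$ graph in the $e_n$ direction. At each of its points $x_0$, with inner normal $\nu$,
$$u(x)=A\,((x-x_0)\cdot\nu)_+^s+o(|x-x_0|^s).$$
\end{thm}

With no flatness assumption we obtain the following.

\begin{thm}\label{mainS} Let $u$ be a minimizer in $\Omega$. Then $F(u)$ has locally finite $\mathcal H^{n-1}$ measure, and it is a $C^{1,\alpha}$ hypersurface outside a relatively closed set $\Sigma$. If $n=2$ then $\Sigma$ is empty. If $n\ge3$ then $\dim_{\mathcal H}\Sigma\le n-2-\gamma$ for some $\gamma=\gamma(n,s,p)>0$.
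\end{thm}

The starting point is the idea of \cite{DR,DSS}, which has its roots in \cite{D}. The difference between $u$ and the profile $U=(x_n)_+^s$ is measured by a domain variation, that is, by the displacement of the level sets. In the limit this displacement solves a linear equation with a Neumann condition.

For $p\ne2$ the linear equation has new features. Its kernel vanishes or blows up on the whole hyperplane $\{y_n=x_n\}$. Its order is $2-p(1-s)$, which is not positive when $p\ge2/(1-s)$; the same threshold appears in the interior theory \cite{GJS}. Also, neither an extension nor a monotonicity formula is available. We therefore use no interior Harnack inequality for the domain variations. Instead we show that their upper and lower limits satisfy opposite inequalities with \emph{the same} nonlocal term, and this forces the two limits to agree whatever the order is. Theorem \ref{mainS} then follows by summing over all scales the gain in the translation argument of Savin and Valdinoci \cite{SV} and of Cinti, Serra and Valdinoci \cite{CSV}.

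Here is the plan of the paper. Section 2 collects the basic properties of minimizers. Section 3 describes the domain variations and the linearized problem, and Section 4 contains the Harnack inequality at the boundary. Theorems \ref{mainT} and \ref{mainS} are proved in Sections 5 and 6. The Liouville theorem for the linearized problem is proved in Section 7.

\section{Preliminaries}

\subsection{Notation}
We write $x=(x',x_n)$, $t_\pm=\max\{\pm t,0\}$ and
$$H=\{x_n>0\},\qquad B_r^+=\overline{B_r}\cap\overline H,\qquad Q=B_{1/8}(\tfrac34e_n).$$
A vector $h$ is tangential if $h_n=0$. We also set
$$g(t)=|t|^{p-2}t,\qquad K(z)=|z|^{-n-sp},\qquad \dd u=u(x)-u(y).$$
Inside integrals, $K$ alone means $K(y-x)$. We denote by $\cL_\delta u(x)$ the part of the integral $\cL u(x)$ which comes from $B_\delta(x)$. Constants depending only on $n,s,p$ are called universal.

\begin{defn} A function $u\ge0$ on $\R^n$ is a minimizer in $\Omega$ if $u\in W^{s,p}_{loc}(\Omega)$, $\int u^{p-1}(1+|y|)^{-n-sp}dy<\infty$, and
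$$J(v)-J(u):=\iint(|\dd v|^p-|\dd u|^p)K+\int(\chi_{\{v>0\}}-\chi_{\{u>0\}})\ge0$$
whenever $v-u\in W^{s,p}(\R^n)$ has compact support in $\Omega$.
\end{defn}

This includes the minimizers of finite energy with prescribed nonnegative values outside $\Omega$. The rescalings $u_{x_0,r}(x)=r^{-s}u(x_0+rx)$ are again minimizers. A blow-up at $x_0$ is a locally uniform limit of $u_{x_0,r_k}$ with $r_k\to0$.

\subsection{The profile $U$}
Let $U(t)=t_+^s$ and $U(x)=U(x_n)$. It is shown in \cite[Section 3]{IMS} that
$$\PV\int_\R g(U(t)-1)|t-1|^{-1-sp}dt=0.$$
Integration along the lines through $x$ gives $\cL U=0$ in $H$. The same holds if $K(z)$ is replaced by $K(Mz)$ with $M$ invertible. The change of variables in the next lemma is also taken from \cite{IMS}.

\begin{lem}\label{barrier} Let $\varphi\in C^2(\R^n)$ satisfy $|\nabla\varphi|+|D^2\varphi|\le\eps$ with $\eps$ small, and let $W(y)=U(y_n+\varphi(y))$. If $t_0:=x_n+\varphi(x)>0$ and $\delta\le t_0/4$, then
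$$|\cL W(x)|\le C\eps,\qquad|\cL_\delta W(x)-\cL_\delta U(t_0e_n)|\le C(t_0)\,\eps\,\delta^{p-sp}.$$
Here $C$ is universal and $C(t_0)$ is locally bounded on $(0,\infty)$.
\end{lem}

\begin{proof} Let $y-x=\Psi(Z)$ be the inverse of $Z=y-x+(\varphi(y)-\varphi(x))e_n$, and let $M=D\Psi(0)$. Then $|M-I|\le C\eps$ and $|D\Psi(Z)-M|\le C\eps\min\{|Z|,1\}$. In the variable $Z$ the integrand of $\cL W(x)$ is
$$f(Z_n)K(\Psi(Z))\det D\Psi(Z),\qquad f(t):=g(U(t_0+t)-U(t_0)).$$
We have $|f(t)|\le|t|^{s(p-1)}$ for all $t$, and for $|t|\le t_0/2$
$$|f(t)|\le C(t_0)|t|^{p-1},\qquad|f(t)+f(-t)|\le C(t_0)|t|^p.$$
The sets $\{|\Psi(Z)|<\delta\}$ and $\{|MZ|<\delta\}$ differ by a set of measure at most $C\eps\delta^{n+1}$, which contributes at most $C(t_0)\eps\delta^{p-sp}$. In particular the principal value may be computed with the sets $\{|MZ|<\delta\}$.

Now replace $K(\Psi(Z))\det D\Psi(Z)$ by $K(MZ)\det M$. The error in the kernel is at most $C\eps\min\{|Z|,1\}K(Z)$. It contributes $C\eps$ to $\cL W(x)$ and $C(t_0)\eps\delta^{p-sp}$ to $\cL_\delta W(x)$. With the new kernel the integral over $\R^n$ vanishes, which gives the first estimate. In the integral over $\{|MZ|<\delta\}$ only the even part of $f$ counts. Hence replacing $M$ by $I$ changes it by at most $C(t_0)\eps\delta^{p-sp}$.
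\end{proof}

\subsection{Growth and nondegeneracy}
The estimates of this subsection and the next are of a standard kind (compare \cite{Co,RW1,CM}), and we claim no novelty for them. Balls may have any center, which we take to be $0$.

Let $B_r\Subset B_R\Subset\Omega$, $\kappa\in\R$, $v=(u-\kappa)_\pm$ and $\bar v=(u-\kappa)_\mp$. Then
\begin{multline}\label{DG}
[v]^p_{W^{s,p}(B_r)}+\int_{B_r}\int_{\R^n}v(x)\bar v(y)^{p-1}K\,dy\,dx\le C|\{v>0\}\cap B_R|\\
+\frac{CR^{p-sp}}{(R-r)^p}\int_{B_R}v^p+\frac{CR^{n+sp}}{(R-r)^{n+sp}}\int_{B_R}v\int_{\R^n\setminus B_R}v(y)^{p-1}K(y)\,dy.
\end{multline}
To see this, use the competitor $\tilde u=u\mp\eta^pv$, where $\eta$ is a cutoff between $B_r$ and $B_{(r+R)/2}$. The quantity $|\dd\tilde u|^p-|\dd u|^p$ is bounded as follows.
\begin{itemize}
\item If $v(x)>0=v(y)$ it is nonpositive. If also $x\in B_r$, it is at most $-c\,(v(x)^p+v(x)\bar v(y)^{p-1})$.
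\item If $v(x),v(y)>0$, $x,y\in B_R$ and $\eta(x)\ge\eta(y)$, then by convexity it is at most $-\eta(x)^p|\dd v|^p+C|\dd\eta|^pv(y)^p$.
\item If $v(x),v(y)>0$ and $y\notin B_R$, it is at most $p\,\eta(x)^pv(x)v(y)^{p-1}$.
\end{itemize}
The volume term increases by at most $|\{v>0\}\cap B_R|$, and \eqref{DG} follows. When $v=u$ the volume term decreases. In that case we may drop the first term on the right of \eqref{DG} and add $|\{u>0\}\cap B_r|$ on the left.

Inequality \eqref{DG} says that $u$ belongs to the fractional De Giorgi class of Cozzi. By the H\"older estimate and the Harnack inequality of \cite[Section 6]{Co}, $u$ is continuous in $\Omega$, and if $B_{8r}\subset\Omega$ then
\begin{equation}\label{growth}
\sup_{B_r}u+r^{\theta_0}[u]_{C^{\theta_0}(B_r)}+\Big(r^{sp}\int_{\R^n\setminus B_r}u^{p-1}K(y)\,dy\Big)^{\frac1{p-1}}\le C\big(\inf_{B_r}u+r^s\big)
\end{equation}
with $C,\theta_0>0$ universal. (The bound for the integral also follows from the bound for the supremum, by \eqref{DG} with the lower sign and $\kappa=2\sup_{B_{2r}}u+r^s$.)

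\begin{lem}\label{nondeg} If $B_{8r}\subset\Omega$ and $u\le c_0r^s$ in $B_r$, with $c_0$ small universal, then $u=0$ in $B_{r/2}$.
\end{lem}

\begin{proof} Let $r=1$, $r_j=\frac12+2^{-j-1}$ and $m_j=\int_{B_{r_j}}u$. By \eqref{growth} and \eqref{DG} with $v=u$,
$$\|u\|^p_{W^{s,p}(B_{r_{j+1}})}+|\{u>0\}\cap B_{r_{j+1}}|\le C^{j+1}m_j.$$
Since $W^{s,p}$ embeds in $L^q$ for some $q>p$, H\"older's inequality gives $m_{j+1}\le C^{j+1}m_j^{1+1/p-1/q}$. Hence $m_j\to0$ if $c_0$ is small.
\end{proof}

In $\{u>0\}\cap\Omega$ the function $u$ is a weak solution of $\cL u=0$. It is nonnegative in $\R^n$, so the Harnack inequality of \cite{DKP} gives $\sup_{B_r}u\le C\inf_{B_r}u$ whenever $B_{8r}\subset\{u>0\}\cap\Omega$. Together with Lemma \ref{nondeg} this yields, near $F(u)$,
\begin{equation}\label{lower}
u(x)\ge c\,\mathrm{dist}(x,\{u=0\})^s.
\end{equation}

\subsection{Compactness and inner variations}

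\begin{lem}\label{compact} Let $u_k$ be minimizers in $B_{R_k}$ with $R_k\to\infty$ and $0\in F(u_k)$. A subsequence converges locally uniformly to a minimizer $v$ in $\R^n$ with $0\in F(v)$.
\end{lem}

\begin{proof} By \eqref{growth} and \eqref{DG} we may assume that $u_k\to v$ locally uniformly, with local bounds in $W^{s,p}$ and with $\int_{|y|>R}u_k^{p-1}K(y)\,dy\le CR^{-s}$ for $R\le R_k/8$. Lemma \ref{nondeg} gives $0\in F(v)$.

The functional $\langle u_k,\psi\rangle=\iint g(\dd u_k)\,\dd\psi\,K$ is nonpositive for $\psi\ge0$, since lowering $u_k$ does not increase the volume term. So for a cutoff $\eta$ supported in $B_R$,
$$|\langle u_k,\eta(u_k-v)\rangle|\le\|u_k-v\|_{L^\infty(B_R)}|\langle u_k,\eta\rangle|\to0.$$
Up to terms of size $C(\eta)\|u_k-v\|_{L^\infty(B_{2R})}$, the pairing on the left equals
$$\iint_{B_{2R}\times B_{2R}}\eta(x)\,g(\dd u_k)(\dd u_k-\dd v)K\ \ge\ \frac1p\iint_{B_{2R}\times B_{2R}}\eta(x)(|\dd u_k|^p-|\dd v|^p)K.$$
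It follows that $u_k\to v$ strongly in $W^{s,p}_{loc}$.

Given a competitor $\tilde v$ for $v$, take $\eta=1$ on a ball $B$ containing the support of $\tilde v-v$, and compare $u_k$ with $u_k+\eta(\tilde v-u_k)$. Since $\chi_{\{v>0\}}\le\liminf\chi_{\{u_k>0\}}$, we get $J(\tilde v)-J(v)\ge-|\mathrm{supp}\,\eta\setminus B|$. The last measure can be made arbitrarily small.
\end{proof}

\begin{lem}\label{inner} Let $u$ be a minimizer in $B_{32}$ with $0\in F(u)$. Let $\zeta\in C_c^\infty(B_2)$ and $\Phi_h(x)=x-\zeta(x)h$. Then $h\mapsto J(u\circ\Phi_h^{-1})-J(u)$ is smooth near $h=0$, and it is bounded there by $C(\zeta)|h|^2$.
\end{lem}

\begin{proof} Set $K_h=K(\Phi_h(y)-\Phi_h(x))\det D\Phi_h(x)\det D\Phi_h(y)$. After a change of variables the quantity in question becomes
$$\int_{B_3}\int_{B_3}|\dd u|^p(K_h-K)+2\int_{|y|>3}\int_{B_2}(|\dd u|^p-u(y)^p)(K_h-K)-\int_{\{u>0\}}h\cdot\nabla\zeta.$$
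We could subtract $u(y)^p$ because $\int_{B_2}(K_h-K)\,dx=0$ for $|y|>3$. The derivatives of $K_h$ in $h$ are bounded by $C(\zeta)K$. By \eqref{growth} and \eqref{DG} the expression is smooth, with second derivatives bounded by $C(\zeta)$. It attains its minimum value $0$ at $h=0$.
\end{proof}

\subsection{The viscosity conditions}
Continuous weak solutions of $\cL u=0$ are viscosity solutions, by \cite{KKL}. This means the following. Suppose that $u(x)>0$, that $W$ is $C^2$ near $x$ with $\nabla W(x)\ne0$, and that $u-W$ has a local maximum at $x$. Then for all small $\delta$
\begin{equation}\label{visc}
\cL_\delta W(x)+\int_{|y-x|>\delta}g(u(y)-u(x))K\,dy\ge0.
\end{equation}
If $\cL W(x)$ is defined, we let $\delta\to0$ and get
\begin{equation}\label{visc2}
\cL W(x)+\int\big[g(u(y)-u(x))-g(W(y)-W(x))\big]K\,dy\ge0.
\end{equation}
At a local minimum both inequalities are reversed. The condition on the free boundary comes from the next result.

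\begin{prop}\label{exp} There is a universal $A>0$ with the following property. If $0\in F(u)$ and either $B_\rho(\rho e_n)\subset\{u>0\}$ or $B_\rho(-\rho e_n)\subset\{u=0\}$, then $AU$ is a blow-up of $u$ at $0$.
\end{prop}

\begin{proof} Let $v$ be a blow-up. Every blow-up of $v$ at $0$ is a blow-up of $u$, so we may work with $v$.

In the second case $v$ vanishes outside $H$, and $v\le CU$ by \eqref{growth}. Let $a=\limsup v/U$ as $x\to0$ in $H$. Take $r_k\to0$ with $v_k:=v_{0,r_k}\to v_\infty$. There are $a_k\to a$ and $R_k\to\infty$ such that $v_k\le a_kU$ in $B_{R_k}$. Thus $v_\infty\le aU$, and $a>0$ because $0\in F(v_\infty)$.

Suppose that $v_\infty\ne aU$. After multiplying $r_k$ by a constant we have $v_k\le a_kU-c$ on a fixed ball outside $B_2$, for large $k$. Let $W=(1-\tau\eta)^sU$, where $\eta\in C_c^\infty(B_1)$ is a cutoff equal to $1$ near $0$ and $\tau>0$ is small. If $v_k-a_kW$ had a positive maximum over $\overline{B_1}$, it would be attained at a point $x\in B_1\cap H$ with $v_k(x)>0$, and it would be a maximum over $B_{R_k}$. Then \eqref{visc2} and Lemma \ref{barrier} would give
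$$0\le C\tau-c'+CR_k^{-s},$$
where $c'>0$ comes from the fixed ball and does not depend on $\tau$ or $k$. This fails for $\tau$ small and $k$ large. Hence $v_k\le a_kW$ in $B_1$, and so $a\le a_k(1-\tau)^s$, which is absurd for large $k$. We conclude that $v_\infty=aU$.

In the first case $v\ge cU$ by \eqref{lower}, and $a=\liminf v/U$ is positive and finite. The same argument applies with the inequalities reversed and with $W=(1+\tau\eta)^sU$.

Finally, $aU$ is a minimizer. Take $\zeta\ge0$ with $\zeta(0)>0$ in Lemma \ref{inner}, and differentiate in $h_n$ at $h=0$. We obtain $a^pI+\int_{\p H}\zeta=0$, with $I$ independent of $a$. This determines $a$.
\end{proof}

From now on we divide all minimizers by $A$. This only puts a universal factor in front of the volume term, and it allows us to assume $A=1$.

\begin{cor}\label{fbc} Let $x_0\in F(u)$, and let $\ell$ be $C^2$ with $\ell(x_0)=0$ and $\nabla\ell(x_0)\neq0$. If $u\le U(\ell)$ near $x_0$, then $|\nabla\ell(x_0)|\ge1$. If $u\ge U(\ell)$ near $x_0$, then $|\nabla\ell(x_0)|\le1$.
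\end{cor}

\section{Domain variations and the linearized problem}

\subsection{Domain variations}
Let $0<\alpha<s/2$, $R_k\to\infty$ and $\eps_k=R_k^{-\alpha}$. We call $(u_k)$ a \emph{flat sequence} if $u_k$ is a minimizer in $B_{8R_k}$, $0\in F(u_k)$, and
\begin{equation}\label{trap}
U(x_n-\eps_kb(x))\le u_k(x)\le U(x_n+\eps_kb(x))\quad\text{in }B_{R_k},
\end{equation}
where $b(x)=C_0(1+|x|)^{1+\alpha}$ for a fixed $C_0$. The domain variation of $u_k$ is
$$w_k=\frac{u_k^{1/s}-x_n}{\eps_k}\qquad\text{on }D_k:=\overline{\{u_k>0\}}\cap B_{R_k}.$$
Thus $u_k(x)=U(x_n+\eps_kw_k(x))$ and $|w_k|\le b$ on $D_k$.

Let $B$ be a fixed ball and let $\varphi$ range in a bounded subset of $C^1$. Then
\begin{equation}\label{order}
w_k\le\varphi\ \text{ on }D_k\cap B\quad\Longrightarrow\quad u_k\le U(x_n+\eps_k\varphi)\ \text{ in }B.
\end{equation}
For large $k$ the same holds with both inequalities reversed, the conclusion being valid in any smaller concentric ball. Indeed, if $x\notin D_k$ then we reach $F(u_k)$ by moving upward a distance at most $C\eps_k$. At that point $x_n+\eps_k\varphi\le0$, and this function is increasing in $x_n$.

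We also need to control the far interactions. Let $W_k\ge0$ satisfy \eqref{trap}, possibly with a larger $C_0$, and let $W_k\le C(1+|y|)^s$ in $\R^n$. If $x$ and $m$ stay bounded and $R$ stays away from $0$, then
\begin{equation}\label{far}
\frac1{\eps_k}\int_{|y-x|>R}|g(u_k(y)-m)-g(W_k(y)-m)|\,K\,dy\le CR^{\alpha-s}+CR_k^{\alpha-s}.
\end{equation}
Indeed, by \eqref{growth} the region $|y|>R_k$ gives the last term. In the part of $B_{R_k}$ where $\rho<|y-x|<2\rho$, the difference is at most $f(y_n+\tau)-f(y_n-\tau)$. Here $f=g(U-m)$ is nondecreasing and $\tau=C\eps_k\rho^{1+\alpha}\le C\rho$. Integration in $y_n$ gives at most $C\tau\rho^{s(p-1)}$. So this part contributes $C\rho^{\alpha-s}$, and we sum over dyadic $\rho$.

\subsection{The linearized problem}
For $t_0,t>0$ and $x,y\in H$ set
$$P(t_0,t)=|t^s-t_0^s|^{p-2}t^{s-1}=\frac{\p_t\,g(t^s-t_0^s)}{s(p-1)},\qquad G(x,y)=P(x_n,y_n)K(y-x).$$
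The linearized problem is
\begin{equation}\label{linear}
\begin{cases}Lw(x):=\displaystyle\PV\int_H(w(y)-w(x))\,G(x,y)\,dy=0&\text{in }H,\\ w_n=0&\text{on }\p H.\end{cases}
\end{equation}

We record some properties of $L$. It commutes with tangential translations, and $L[w(r\,\cdot)]=r^{1+s}(Lw)(r\,\cdot)$. The substitution $y=x+x_nz$ gives
$$G(x,y)\,dy=x_n^{-1-s}d\mu(z),\qquad d\mu=P(1,1+z_n)K(z)\,dz\quad\text{on }\{z_n>-1\}.$$
Near $0$ the density of $\mu$ is $s^{p-2}|z_n|^{p-2}K(z)(1+O(|z|))$. Hence for $\delta\le1/2$
\begin{equation}\label{small}
\Big|\PV\int_{|z|<\delta}(\Theta(z)-\Theta(0))\,d\mu\Big|\le C\|\nabla\Theta\|_{C^1(B_\delta)}\,\delta^{p-sp}.
\end{equation}
The integral of $P(x_n,\cdot)$ over $|t-x_n|<2\rho$ is at most $C\rho^{s(p-1)}$. Therefore
\begin{equation}\label{shell}
\int_{\rho<|y-x|<2\rho}G(x,y)\,dy\le C\rho^{-1-s}\qquad\text{for all }x\in H,\ \rho>0.
\end{equation}

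Affine functions satisfy $Lw=0$. For tangential coordinates this holds by symmetry. For $x_n$ it reduces to
$$\PV\int_0^\infty(t-1)P(1,t)|t-1|^{-1-sp}dt=0,$$
which holds because the substitution $t\mapsto1/t$ changes the sign of the integral. Subtracting a tangent plane and using \eqref{shell}, we obtain
\begin{equation}\label{Lphi}
|L\varphi|\le C(\|\nabla\varphi\|_{L^\infty}+\|D^2\varphi\|_{L^\infty})\quad\text{in }H.
\end{equation}

Fix $\lambda=1+s/2$. A measurable function on $\overline H$ is \emph{admissible} if its absolute value is bounded by a multiple of $(1+|x|)^\lambda$. Test functions are $C^2$, and touching is local and relative to $\overline H$.

\begin{defn} Let $w$ be admissible and upper semicontinuous on $\overline H$. We write $Lw\ge-\eta$ if this holds at each point of $H$ where a test function touches $w$ from above. (At such a point the principal value exists in $[-\infty,\infty)$.) We call $w$ a subsolution of \eqref{linear} if $Lw\ge0$ and if $\varphi_n(x)\ge0$ whenever $\varphi$ touches $w$ from above at $x\in\p H$. The inequality $Lw\le\eta$ and supersolutions are defined by changing signs. A solution is both a subsolution and a supersolution.
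\end{defn}

The next theorem is proved in Section 7. It fixes the exponent $\alpha$.

\begin{thm}\label{liouville} There is a universal $\alpha\in(0,s/2)$ such that every solution of \eqref{linear} with $|w|\le C(1+|x|)^{1+\alpha}$ has the form $w=c+\xi\cdot x'$.
\end{thm}

To pass to the limit we need a version of the interior inequality with two functions. Let $w,f$ be admissible, with $w$ upper semicontinuous and $f\le w$ a.e. We call $(w,f)$ a \emph{subpair} if
$$\PV\int(f(x+x_nz)-w(x))\,d\mu(z)\ge0$$
at each $x\in H$ where a test function touches $w$ from above. Thus $Lw\ge0$ means that $(w,w)$ is a subpair.

\begin{lem}\label{sum} If $(w_1,f_1)$ and $(w_2,f_2)$ are subpairs, then so is $(w_1+w_2,f_1+f_2)$.
\end{lem}

\begin{proof} We double the variables as in \cite{CIL}. Let $\varphi$ touch $w_1+w_2$ from above at $x_0\in H$. We may assume that the contact is strict. Let $(x,\tilde x)$ maximize
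$$w_1(x)+w_2(\tilde x)-\varphi(x)-j|x-\tilde x|^2$$
in a fixed small neighborhood of $(x_0,x_0)$. As $j\to\infty$, both points tend to $x_0$, $j|x-\tilde x|^2\to0$, and $w_1(x)+w_2(\tilde x)\to(w_1+w_2)(x_0)$. Adding the two subpair inequalities gives
$$\PV\int\big[f_1(x+x_nz)+f_2(\tilde x+\tilde x_nz)-w_1(x)-w_2(\tilde x)\big]d\mu\ge0.$$
For $\delta$ small and a.e. $|z|<\delta$, the bracket is at most $\Theta(z)-\Theta(0)$, where
$$\Theta(z)=\varphi(x+x_nz)+j|x-\tilde x+(x_n-\tilde x_n)z|^2.$$
The $C^2$ norm of $\Theta$ is bounded independently of $j$. By \eqref{small}, the region $|z|<\delta$ contributes at most $C\delta^{p-sp}$. The functions $x\mapsto\int_{|z|>\delta}f_i(x+x_nz)\,d\mu$ are continuous, because $\mu$ is absolutely continuous and $\int_{|z|>\delta}|z|^\lambda d\mu<\infty$. We let $j\to\infty$ and then $\delta\to0$.
\end{proof}

\section{Harnack inequality}

In this section we prove that the oscillation decays at points of $\p H$. We do not assume continuity up to $\p H$, since that is how the result will be used.

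\begin{thm}\label{mainH} There are universal constants $\theta\in(0,s/2)$ and $C$ such that the following holds for $0<r\le1$.
\begin{enumerate}
\item[(i)] Let $w^*$ be a subsolution and $w_*\le w^*$ a supersolution of \eqref{linear}. Assume that they agree in $H$ and that $|w^*|,|w_*|\le(1+|x|)^\lambda$. Then
$$\sup_{B_r^+}w^*-\inf_{B_r^+}w_*\le Cr^\theta.$$
\item[(ii)] Let $w$ be continuous, with $Lw=0$ and $|w|\le x_n(1+|x|)^{\lambda-1}$. Then $\osc_{B_r\cap H}(w/x_n)\le Cr^\theta$.
\end{enumerate}
\end{thm}

As in Silvestre \cite{S}, the gain comes from the interaction with a distant set. Define
$$T(v)=\sum_{i\ge0}2^{-i(1+s)}\sup\{v_-(x):x\in\overline H,\ 2^i<|x|\le2^{i+1}\}.$$
Suppose that $Lv\le\eta$, and that the minimum of $v$ over $B_1^+$ is nonpositive and attained at $x\in B_{1/2}\cap H$. Then a constant touches $v$ from below at $x$. Also $v-v(x)\ge v_+$ in $B_1^+$, and $v-v(x)\ge-v_-$ everywhere. Since $G(x,\cdot)\ge c$ on $Q$, \eqref{shell} gives
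\begin{equation}\label{basic}
c\int_Qv_+\le\int_{B_1^+}v_+(y)\,G(x,y)\,dy\le\eta+CT(v).
\end{equation}

\begin{lem}\label{hopf} Let $Lv\le\eta$, $v\ge0$ in $B_1^+$, and $m:=\int_Qv>0$. If $\eta+T(v)\le c_1m$, with $c_1$ small universal, then $v\ge c\,m\,x_n$ in $B_{1/4}^+$. If moreover $v$ is a supersolution of \eqref{linear}, then $v\ge c\,m$ in $B_{1/4}^+$.
\end{lem}

\begin{proof} Let $\zeta\ge0$ be smooth, radial about $e_n/16$, and positive exactly in $B_{3/8}(e_n/16)$, with negative radial derivative in the punctured ball. Put $\varphi=c_1m\,x_n\zeta$ in the first case and $\varphi=c_1m\,\zeta$ in the second.

Suppose that $v-\varphi$ has a negative minimum over $B_1^+$. It is attained at a point where $\varphi>0$. This point is not on $\p H$: in the first case $\varphi=0$ on $\p H$, and in the second case we would have $\varphi_n>0$ there. By \eqref{basic} and \eqref{Lphi} we get $m\le Cc_1m$, which is false for $c_1$ small. Hence $v\ge\varphi$ in $B_1^+$.
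\end{proof}

\begin{proof}[Proof of Theorem \ref{mainH}] Let $d=0$ in case (i). In case (ii) let $d=1$ and $w^*=w_*=w$. We construct nested intervals $[a_j,b_j]$ of length $N4^{-j\theta}$ such that
$$a_jx_n^d\le w_*\le w^*\le b_jx_n^d\quad\text{in }B^+_{4^{-j}}.$$
For $j\le j_0$ we center them at $0$, which is possible if $N=8\cdot4^{j_0}$. Suppose that they are given up to some $j\ge j_0$, and let $r=4^{-j}$. The functions
$$\frac{(w_*-a_jx_n^d)(rx)}{Nr^{\theta+d}},\qquad\frac{(b_jx_n^d-w^*)(rx)}{Nr^{\theta+d}}$$
add up to $x_n^d$ in $H$. So one of them, say $v$, has $\int_Qv\ge\frac12\int_Qx_n^d$. It satisfies $Lv\le0$ and $v\ge0$ in $B_1^+$, and in case (i) it is a supersolution. Moreover
$$v_-\le((4|x|)^\theta-1)|x|^d\ \text{ for }1<|x|\le1/r,\qquad v_-\le Cr^{-\theta-d}(r|x|)^\lambda\ \text{ for }|x|>1/r.$$
Hence $T(v)\le C\theta+Cr^{s/2}$, with $C$ independent of $j_0$ and of $\theta<s/2$. For $\theta$ small and $j_0$ large, Lemma \ref{hopf} gives $v\ge c\,x_n^d$ in $B_{1/4}^+$. This produces the next interval, provided $4^{-\theta}\ge1-c$.
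\end{proof}

\section{Improvement of flatness}

As in \cite{CRSa}, flatness has to be assumed on a range of scales. We say that $u$ is \emph{$k$-flat} if for each $j=0,\dots,k$ there is a unit vector $\nu_j$ with
\begin{equation}\label{kflat}
U(x\cdot\nu_j-2^{-j(1+\alpha)})\le u(x)\le U(x\cdot\nu_j+2^{-j(1+\alpha)})\quad\text{in }B_{2^{-j}}.
\end{equation}
Comparing two consecutive inequalities in the direction of $\nu_j-\nu_{j+1}$, we find
\begin{equation}\label{nu}|\nu_j-\nu_{j+1}|\le C2^{-j\alpha}.\end{equation}

\begin{thm}\label{iflat} There is a universal $k_0$ such that, if $u$ is a minimizer in $B_8$ with $0\in F(u)$ and $u$ is $k$-flat for some $k\ge k_0$, then $u$ is $(k+1)$-flat.
\end{thm}

The proof rests on two lemmas about a flat sequence $(u_k)$. For $(y',t)\in H$ we introduce the mean displacement of the level set $\{u_k=t^s\}$,
$$f_k(y',t)=\frac1{\eps_k}\int_{t-1}^{t+1}\big(\chi_{\{u_k(y',y_n)>t^s\}}-\chi_{\{y_n>t\}}\big)\,dy_n.$$
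On bounded sets, \eqref{trap} shows that the integrand vanishes unless $|y_n-t|\le C\eps_k$. We pass to a subsequence along which $f_k$ converges weakly-$*$ in $L^\infty$, on each bounded subset of $H$, to a function $f$.

For $x\in\overline H$ let $w^*(x)$ and $w_*(x)$ be the upper and lower limits of $w_k(y)$ as $k\to\infty$ and $y\to x$, $y\in D_k$. These functions are upper and lower semicontinuous respectively, and $|w^*|,|w_*|\le b$. For $t>0$ and $k$ large, $f_k(y',t)$ lies between the extreme values of $w_k$ on the segment $\{y'\}\times[t-C\eps_k,t+C\eps_k]$. Hence
$$w_*\le f\le w^*\quad\text{a.e. in }H.$$

We shall use the following standard construction. Let $\varphi\in C_c^2(\R^n)$ touch $w^*$ from above at $x\in\overline H$, strictly in $\overline{B_r(x)}\cap\overline H$. Along a subsequence, the maximum $d_k$ of $w_k-\varphi$ over $D_k\cap\overline{B_r(x)}$ tends to $0$ and is attained at points $x_k\to x$. By \eqref{order},
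\begin{equation}\label{Wk}
W_k(y):=U\big(y_n+\eps_k(\varphi(y)+d_k)\big)\ge u_k(y)\ \text{ in }B_r(x),\qquad W_k(x_k)=u_k(x_k).
\end{equation}
The same construction applies to $w_*$, in a smaller ball.

\begin{lem}\label{interior} We have $w^*=w_*$ in $H$. Moreover $Lw^*\ge0$ and $Lw_*\le0$.
\end{lem}

\begin{proof} We first show that $(w^*,f)$ is a subpair. Let $x\in H$ in \eqref{Wk}, and set
$$c_k=w_k(x_k)\to w^*(x),\qquad t_k=u_k(x_k)^{1/s}\to x_n.$$
The function $U_k(y)=U(y_n+\eps_kc_k)$ satisfies $U_k(x_k)=t_k^s$ and $\cL U_k(x_k)=0$. We subtract this identity from \eqref{visc}, and use Lemma \ref{barrier} and \eqref{far}. With $K_{\delta,R}=K\chi_{B_R\setminus B_\delta}$ we get
$$\frac1{\eps_k}\int\big[g(u_k(y)-t_k^s)-g(U_k(y)-t_k^s)\big]K_{\delta,R}(y-x_k)\,dy\ge-C\delta^{p-sp}-CR^{\alpha-s}-o(1).$$
By the definition of $P$, the left side equals
$$s(p-1)\int_0^\infty P(t_k,t)\int\frac{\chi_{\{u_k(y)>t^s\}}-\chi_{\{y_n>t-\eps_kc_k\}}}{\eps_k}\,K_{\delta,R}(y-x_k)\,dy\,dt.$$
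The fraction vanishes unless $|y_n-t|\le C\eps_k$. The kernel $K_{\delta,R}$ is bounded, compactly supported and continuous off two spheres, and $P(t_k,\cdot)\to P(x_n,\cdot)$ in $L^1_{loc}([0,\infty))$. So we may replace $y_n$ by $t$ in the kernel, with an error $o(1)$. The integral in $y_n$ then produces $f_k(y',t)-c_k$. Hence the expression converges to
$$s(p-1)\int_{\{\delta<|y-x|<R\}\cap H}(f(y)-w^*(x))\,G(x,y)\,dy.$$
Letting $R\to\infty$ and $\delta\to0$ we see that $(w^*,f)$ is a subpair.

In the same way $(-w_*,-f)$ is a subpair. By Lemma \ref{sum}, so is $(w^*-w_*,0)$. This says that $w^*-w_*\le0$ at every point of $H$ where it is touched from above. Given $x_0\in H$ and $M$ large, the function $w^*-w_*-M|x-x_0|^2$ has a local maximum near $x_0$, with value at least $(w^*-w_*)(x_0)$. Therefore $w^*=w_*$ in $H$, and both agree a.e. with $f$.
\end{proof}

\begin{lem}\label{boundary} The function $w^*$ is a subsolution of \eqref{linear}, and $w_*$ is a supersolution.
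\end{lem}

\begin{proof} We treat $w^*$; the other case is symmetric. Suppose that a test function touches $w^*$ from above at $x\in\p H$, with normal derivative $-2\beta<0$. We add $\beta y_n+|y-x|^2$ to it and cut off. This gives a function $\varphi$ as in \eqref{Wk}, with
$$\varphi_n(x)=-\beta,\qquad w^*\le\varphi-\beta y_n\quad\text{in }B_r(x)\cap\overline H.$$
For large $k$ we have $|e_n+\eps_k\nabla\varphi(x_k)|<1$. By Corollary \ref{fbc}, $x_k\notin F(u_k)$. So $u_k(x_k)>0$, and \eqref{visc2} holds at $x_k$ with $W=W_k$.

By Lemma \ref{barrier} and \eqref{far}, the term $\cL W_k(x_k)$ and the integral outside $B_r(x)$ are together at most $C\eps_k$. In $B_r(x)$ the integrand is nonpositive. Fix $\rho<r$. On $x+\rho Q$ we have $w_k\le\varphi+d_k-\beta\rho/2$ for large $k$. Since $u_k(x_k)\to0$, the integral over this set is at most
$$-c\,\eps_k\beta\rho\cdot\rho^{s(p-1)-1}\cdot\rho^{-sp}=-c\,\eps_k\beta\rho^{-s}.$$
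Thus $c\beta\rho^{-s}\le C$ with $C$ independent of $\rho$, which is false for small $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iflat}] Suppose that there are counterexamples for arbitrarily large $k$. We rotate each of them so that $\nu_k=e_n$, and we rescale it to $u_k=u_{0,2^{-k}}$. By \eqref{kflat} and \eqref{nu}, $(u_k)$ is a flat sequence with $R_k=2^k$.

By the two lemmas, Theorem \ref{mainH}(i) applies at every point of $\p H$, after a translation and a normalization. Hence $w^*=w_*$ on all of $\overline H$. This function solves \eqref{linear}, is bounded by $b$, and vanishes at $0$ because $w_k(0)=0$. By Theorem \ref{liouville} it equals $\xi\cdot x'$.

Therefore $w_k-\xi\cdot x'\to0$ uniformly on $D_k\cap B_1$. Let $\nu$ be the unit vector in the direction of $(\eps_k\xi,1)$. The latter vector has length $1+O(\eps_k^2)$, so \eqref{order} gives
$$U(x\cdot\nu-o(\eps_k))\le u_k\le U(x\cdot\nu+o(\eps_k))\quad\text{in }B_{1/2}.$$
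For large $k$ this implies \eqref{kflat} with $j=k+1$, a contradiction.
\end{proof}

\begin{cor}\label{epsreg} There is a universal $\eps_0$ with the following property. Let $u$ be a minimizer in $B_{10}$ with $|u-U|\le\eps_0$ in $B_3$. Then $F(u)\cap B_{1/2}$ is a graph in the $e_n$ direction with universal $C^{1,\alpha}$ norm. For each of its points $x_0$, with inner normal $\nu$, and for $|x|<1$,
\begin{equation}\label{expansion}
U(x\cdot\nu-C|x|^{1+\alpha})\le u(x_0+x)\le U(x\cdot\nu+C|x|^{1+\alpha}).
\end{equation}
\end{cor}

\begin{proof} By Lemma \ref{nondeg}, $U(x_n-\eps)\le u\le U(x_n+\eps)$ in $B_2$, where $\eps\to0$ as $\eps_0\to0$. Fix $k_1\ge k_0$ large. If $\eps_0$ is small and $x_0\in F(u)\cap B_1$, then $u(x_0+\cdot)$ is $k_1$-flat with all $\nu_j=e_n$. By Theorem \ref{iflat} it is $k$-flat for all $k$. By \eqref{nu}, the $\nu_j$ converge to a vector $\nu(x_0)$ with $|\nu(x_0)-e_n|\le C2^{-k_1\alpha}$, and \eqref{expansion} holds.

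Since $F(u)\cap B_1$ lies in $\{|x_n|\le\eps\}$, it follows that each vertical line through $B_{1/2}$ meets it exactly once. Comparing \eqref{expansion} at two points gives $|\nu(x_0)-\nu(x_1)|\le C|x_0-x_1|^\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainT}] We claim that there is a universal $\eps_1>0$ with the following property. If $u$ is a minimizer in $B_{1/4}$, $0\in F(u)$, and $u=0$ in $B_{1/4}\cap\{x_n\le-\eps_1\}$, then $|u_{0,r}-U|\le\eps_0$ in $B_3$ for some $r\in[\eps_1,1/40]$.

If not, take counterexamples with $\eps_1=k^{-2}$ and rescale them at scale $1/k$. By Lemma \ref{compact} a subsequence converges to a minimizer $v$ which vanishes outside $H$ and has $0\in F(v)$. By Proposition \ref{exp}, $|v_{0,\rho}-U|\le\eps_0/2$ in $B_3$ for some $\rho\le1$. Then $r=\rho/k$ has the required property for large $k$, and the claim follows.

Now let $\bar\eps=\eps_1/100$. The claim and Corollary \ref{epsreg} show that $F(u)$ is a $C^{1,\alpha}$ graph in $B_{\eps_1/2}(x_0)$, for each $x_0\in F(u)\cap B_{3/4}$. By \eqref{flat} these pieces form a single graph. The expansion of $u$ follows from \eqref{expansion}.
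\end{proof}

\section{The singular set}

We call a scale $r$ \emph{good} at $x_0\in F(u)$ if $B_{10r}(x_0)\subset\Omega$ and $u_{x_0,r}$ is within $\eps_0$ of a rotation of $U$ in $L^\infty(B_3)$. Let $\Sigma$ be the set of points with no good scale. By Corollary \ref{epsreg}, $F(u)\setminus\Sigma$ is a relatively open $C^{1,\alpha}$ hypersurface, and at each of its points all small scales are good.

To count the bad scales we compare $u$ with its translations, as in \cite{SV,CSV}. For $h\in\R^n$ let
$$\Gamma_h(x,y)=\int_0^{(u(x+h)-u(x))_+}\int_0^{(u(y+h)-u(y))_-}|u(x)-u(y)+\sigma+\tau|^{p-2}\,d\tau\,d\sigma.$$

\begin{lem}\label{upper} If $u$ is a minimizer in $B_{32}$ and $0\in F(u)$, then for small $|h|$
$$\iint_{B_1\times B_1}\Gamma_hK\le C|h|^2.$$
\end{lem}

\begin{proof} Let $v=u\circ\Phi_h^{-1}$ be as in Lemma \ref{inner}, with $\zeta=1$ in $B_{3/2}$. Then $v=u(\cdot+h)$ in $B_1$. Put $v_1=\max\{u,v\}$ and $v_2=\min\{u,v\}$, and consider
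$$|\dd u|^p+|\dd v|^p-|\dd v_1|^p-|\dd v_2|^p.$$
This vanishes unless $v-u$ has opposite signs at $x$ and $y$. If $(v-u)(x)=a_1>0$ and $(v-u)(y)=-a_2<0$, it equals
$$p(p-1)\int_0^{a_1}\int_0^{a_2}|\dd u+\sigma+\tau|^{p-2}\,d\tau\,d\sigma.$$
The volume terms of $v_1,v_2$ have the same sum as those of $u,v$. Since $J(v_i)-J(u)\ge0$, we get $c\iint_{B_1\times B_1}\Gamma_hK\le J(v)-J(u)\le C|h|^2$.
\end{proof}

Fix a dense sequence $(\omega_i)$ of unit vectors, and let
$$S_N=\{(x,y)\in B_N\times B_N:|x-y|>1/N\}.$$

\begin{lem}\label{lowerG} There is a universal integer $N\geq 5$ with the following property. Let $u$ be a minimizer in $B_{2N}$ with $0\in F(u)$, and assume that no scale in $[1/N,1]$ is good at $0$. Then for some $i\le N$,
$$\iint_{S_N}\Gamma_{t\omega_i}K\ge t^2/N\qquad\text{for all }0<t<1/N.$$
\end{lem}

\begin{proof} Let $u_N$ be counterexamples. Along a subsequence, $u_N\to v$ as in Lemma \ref{compact}.

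Suppose first that $v$ is monotone in each direction $\omega_i$. The vectors along which $v$ is nondecreasing form a closed convex cone $\mathcal C$ with $\mathcal C\cup(-\mathcal C)=\R^n$. Such a cone contains a closed half-space, so $v$ is a monotone function of one variable. Since $0\in F(v)$, the set $\{v>0\}$ is a half-space with $0$ on its boundary. By Proposition \ref{exp}, some fixed scale $\rho\le1$ is good for $u_N$ when $N$ is large. This is a contradiction.

Hence there are a direction $\omega=\omega_i$ and two segments, oriented by $\omega$, such that the increment of $v$ is positive on the first and negative on the second. By passing to subsegments we may assume that the ranges of $v$ on the two closed segments are disjoint. We thicken the segments to closed cylinders $Z_1,Z_2$. If these are thin, the ranges remain disjoint, and the values of $v$ on the two bases of each cylinder remain strictly ordered. For large $N$ and $t<1/N$ we then have
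$$\int_{Z_1}(u_N(x+t\omega)-u_N(x))\,dx\ge ct,\qquad\int_{Z_2}(u_N(y+t\omega)-u_N(y))\,dy\le-ct.$$
Moreover $Z_1\times Z_2\subset S_N$, and on this set the quantity $|u_N(x)-u_N(y)+\sigma+\tau|$ in the definition of $\Gamma_{t\omega}$ lies between two positive constants. So $\iint_{S_N}\Gamma_{t\omega}K\ge ct^2$ with $c$ independent of $N$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainS}] By scaling we may assume that $u$ is a minimizer in $B_{32}$ with $0\in F(u)$, and it suffices to study $F(u)\cap B_{1/2}$. Fix $j_1$ with $2^{-j_1}N\le1/4$. For $j\ge j_1$, let $F_j$ be the set of points of $F(u)\cap B_{1/2}$ with no good scale in $[2^{-j}/N,2^{-j}]$. Choose a maximal $2^{-j}$-separated subset of $F_j$, and let $\mathcal N_j$ be its cardinality.

For each chosen point $x_0$, with $r=2^{-j}$, Lemma \ref{lowerG} gives after scaling
$$\sum_{i\le N}\iint_{(x_0,x_0)+rS_N}\Gamma_{t\omega_i}K\ge r^{n-2}t^2/N\qquad\text{for }t<r/N.$$
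The sets $(x_0,x_0)+rS_N$ lie in $B_1\times B_1$, and they have bounded overlap as both $x_0$ and $j$ vary. We add finitely many of these inequalities, with $t$ small, and use Lemma \ref{upper}. The result is
\begin{equation}\label{count}
\sum_{j\ge j_1}\mathcal N_j\,2^{-j(n-2)}\le C.
\end{equation}
Each $F_j$ contains $\Sigma\cap B_{1/2}$. If $n=2$, then \eqref{count} shows that this set is empty.

Let $n\ge3$. By \eqref{count} there is a universal $j_2$ such that $\mathcal N_j2^{-j(n-2)}\le2^{-n}$ for some $j\in[j_1,j_2]$. Put $d=n-2-1/j_2$. Then $\Sigma\cap B_{1/2}$ is covered by balls centered on $F(u)$ whose radii satisfy $r_i\le1/4$ and $\sum r_i^d\le\frac12(\frac12)^d$. We rescale each of these balls to $B_{1/2}$ and repeat. Each step halves the sum, so $\mathcal H^d(\Sigma\cap B_{1/2})=0$.

It remains to bound the area. Given $x\in(F(u)\setminus\Sigma)\cap B_{1/2}$, let $j\ge j_1$ be the first index with $x\notin F_j$. By Corollary \ref{epsreg}, the area of $F(u)$ in the ball of radius $2^{-j-1}/N$ about $x$ is at most $C2^{-j(n-1)}$. The points with $j=j_1$ are covered by $C$ such balls. The points with a given $j>j_1$ lie in $F_{j-1}$, so they are covered by $C\mathcal N_{j-1}$ such balls. By \eqref{count}, $\mathcal H^{n-1}(F(u)\cap B_{1/2})\le C$.
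\end{proof}

\section{The Liouville theorem for the linearized problem}

We now prove Theorem \ref{liouville}. As in \cite{DSS}, tangential differences reduce the problem to the normal variable. This requires the following fact, which is not evident for viscosity solutions (see \cite{MS} for the local Neumann problem).

\begin{prop}\label{vector} The sum of two solutions of \eqref{linear} is a solution.
\end{prop}

We need two lemmas on the behavior at the boundary.

\begin{lem}\label{lip} Let $v$ be continuous and admissible, with $Lv\ge-C$ and $v\le0$ on $\p H\cap B_2^+$. Then $v\le Nx_n$ in $B_1^+$ for some constant $N$.
\end{lem}

\begin{proof} Let $M=\sup_{B_2^+}|v|$ and $x_0\in\p H\cap B_1^+$. Let $\psi(x')\ge0$ be smooth, with $\psi(0)=0$ and $\psi=1$ for $|x'|\ge1/4$. A negative minimum of $Nx_n+M\psi(x')-v(x_0+x)$ over $B_1^+$ can only occur where $|x'|<1/4$ and $0<x_n<M/N$. Then \eqref{basic} gives $cN\le C'$, with $C'$ independent of $N$ and $x_0$. So for large $N$ this function is nonnegative in $B_1^+$, and we evaluate it at $x'=0$.
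\end{proof}

\begin{lem}\label{average} Let $v$ solve \eqref{linear}, with $v(0)=0$ and $v(x',0)\le C|x'|^2$ near $0$. Then
$$\liminf_{r\to0}\frac1r\int_Qv(rx)\,dx\ge0.$$
\end{lem}

\begin{proof} Choose $\psi\in C_c^\infty(\R^{n-1})$ with $\psi\ge0$, $\psi(0)=0$ and $v\le\psi$ on $\p H\cap B_2^+$. By Lemma \ref{lip}, $v-\psi\le Nx_n$ in $B_1^+$. Let
$$m(r)=\sup_{B_{\sqrt r}\cap H}\frac{v-\psi}{x_n},\qquad m_0=\lim_{r\to0}m(r)\le N.$$
The boundary condition gives $m_0\ge0$. The functions
$$v_r(x)=m(r)\,x_n-r^{-1}(v-\psi)(rx)$$
are nonnegative in $B^+_{1/\sqrt r}$, and $v_r\ge-C|x|^\lambda$ for $|x|\ge1$. Hence $T(v_r)\to0$. Also $Lv_r\le Cr^s$.

If the lemma fails, then $\int_Qv_r\ge\beta>0$ along a sequence $r\to0$. For such $r$ small, Lemma \ref{hopf} gives $v_r\ge c\beta x_n$ near $0$. This means $m_0\le m(r)-c\beta$, which is impossible as $r\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{vector}] Let $w=w_1+w_2$. The interior equation holds by Lemma \ref{sum}. By symmetry, it suffices to exclude that a test function with negative normal derivative touches $w$ from above at $0$. If this happens, we subtract an affine function of $x'$ and dilate, and we obtain
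$$w(0)=0,\qquad w\le M|x'|^2-2\beta x_n\ \text{ in }B_1^+,\qquad\beta>0.$$
Let $\psi\in C_c^\infty(\R^{n-1})$ equal $(M+1)|x'|^2$ for $|x'|\le2$. Let $(x_j,h_j)$ maximize
$$w_1(x)+w_2(x+h)-\psi(x')+\beta x_n-j|h|^2$$
over $x\in B_1^+$ and tangential $h$ with $|h|\le1$. The maximum is nonnegative, and $x_j,h_j\to0$ as $j\to\infty$.

The function $V_j=\psi-\beta x_n-w_1-w_2(\cdot+h_j)$ has a nonpositive minimum over $B_1^+$ at $x_j$. By Lemma \ref{sum} it satisfies $LV_j\le C$, and clearly $T(V_j)\le C$. In $B_1^+$ it converges uniformly to a function which is at least $\beta x_n$. If $x_j\in H$ for infinitely many $j$, we restrict the middle integral in \eqref{basic} to $\rho Q$ and get $c\beta\rho^{-s}\le C$ for all $\rho<1$. This is impossible, so we can fix a large $j$ with $x_j\in\p H$.

Put $\xi_2=2jh_j'$ and $\xi_1=\nabla\psi(x_j')-\xi_2$, and define
\begin{align*}
v_1(y)&=w_1(x_j+y)-w_1(x_j)-\xi_1\cdot y',\\
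v_2(y)&=w_2(x_j+h_j+y)-w_2(x_j+h_j)-\xi_2\cdot y'.
\end{align*}
Moving the points $x$ and $x+h$ separately along $\p H$, we see that $v_i(y',0)\le C|y'|^2$ near $0$. Moving them together, we see that $v_1+v_2\le C|y'|^2-\beta y_n$ near $0$. This contradicts Lemma \ref{average}, applied to $v_1$ and $v_2$.
\end{proof}

Next we estimate tangential differences. We may assume that $\theta\le(1-s)/3$ in Theorem \ref{mainH}.

\begin{lem}\label{tang} If $w$ solves \eqref{linear} and $|w|\le(1+|x|)^\lambda$, then
$$|w(x+h)-w(x)|\le C|h|^\theta\quad\text{for }x\in B_1^+\text{ and tangential }h,\ |h|\le1.$$
\end{lem}

\begin{proof} We first prove the estimate at the point $e_n$, for small $|h|$. The function $v=w(\cdot+h)-w$ satisfies $Lv=0$. For $M$ large universal, $v-M|x-e_n|^2$ attains its maximum over $\overline{B_{1/2}(e_n)}$ at some $x\in B_{1/4}(e_n)$, and $v(x)\ge v(e_n)$. Let $2|h|<\delta<1/4$ and $G_\delta(y)=G(x,y)\chi_{\{|y-x|>\delta\}}$. From $Lv(x)\ge0$ and \eqref{small},
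$$v(x)\int_HG_\delta\le C\delta^{p-sp}+\int_Hw(y)\big(G_\delta(y-h)-G_\delta(y)\big)\,dy.$$
The last integral is at most $C|h|\delta^{-2-s}$. Indeed $|\nabla_{y'}G|\le CG/|y-x|$, and we can use \eqref{shell}. As for the truncation, on each horizontal hyperplane the balls $B_\delta(x)$ and $B_\delta(x+h)$ differ by a set of measure at most $C|h|\delta^{n-2}$, and this gives the same bound. Since $\int_HG_\delta\ge c$, the choice $\delta=|h|^{1/3}$ yields $v(e_n)\le C|h|^{(1-s)/3}$. The same applies to $-v$.

In general we may assume $x=te_n$, after a tangential translation. If $|h|\ge ct$, we use Theorem \ref{mainH}(i). Otherwise we apply the first step to $t^{-\theta}(w(ty)-w(0))$, which is bounded by $C(1+|y|)^\lambda$ by the same theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liouville}] We take $\alpha=\theta/2$. Let $v$ be any solution with $|v|\le C(1+|x|)^\sigma$, where $0\le\sigma\le\lambda$. We apply the previous results to $R^{-\sigma}v(Rx)$, $R\ge1$, and obtain two facts.
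\begin{enumerate}
\item[(a)] If $\sigma<\theta$ then $v$ is constant, by Theorem \ref{mainH}(i).
\item[(b)] For tangential $h$, the difference $v(\cdot+h)-v$ is a solution bounded by $C(h)(1+|x|)^{\sigma-\theta}$, by Proposition \ref{vector} and Lemma \ref{tang}.
\end{enumerate}
Consequently all tangential differences of $w$ of some fixed order vanish. So $w(\cdot,x_n)$ is a polynomial for each $x_n$, and by its growth it is affine:
$$w=q_0(x_n)+\sum_{i<n}q_i(x_n)\,x_i.$$
For $i\ge1$ the function $q_i=w(\cdot+e_i)-w$ is a solution. Evaluating $w$ at $x'=0$ and at $x'=(1+x_n)e_i$ gives $|q_i|\le C(1+x_n)^\alpha$. Hence $q_i$ is constant, by (a).

It follows that $q=q_0-q_0(0)$ is a solution which vanishes on $\p H$. By Lemma \ref{lip} and the growth assumption, $|q|\le Cx_n(1+x_n)^\alpha$. Theorem \ref{mainH}(ii), applied to $R^{-1-\alpha}q(Rx_n)$, gives
$$\osc_{0<x_n<\rho}\frac q{x_n}\le C\rho^\theta R^{\alpha-\theta}\to0\quad\text{as }R\to\infty.$$
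Thus $q$ is a multiple of $x_n$, and the boundary condition forces $q=0$.
\end{proof}

\end{document}
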